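# Admissible supersingular representations over local fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a local field of characteristic $p$, $G$ a connected reductive $F$-group, and $C$ any field of characteristic $p$. We prove that $G(F)$ has an irreducible admissible supersingular $C$-representation with any prescribed central character. This settles the case left open by Herzig, Kozioł and Vignéras, and completes the answer to a question of Abe, Henniart, Herzig and Vignéras.

## 1. Introduction

Let $F$ be a non-archimedean local field of residue characteristic $p$, let $G$ be a connected reductive $F$-group, and let $Z$ be the group of $F$-points of its centre. Let $C$ be a field of characteristic $p$. All representations are smooth.

An irreducible admissible $C$-representation of $G(F)$ is *supercuspidal* if it is not a subquotient of a representation parabolically induced from an irreducible admissible representation of a proper Levi subgroup. This is equivalent to being *supersingular*. All irreducible admissible representations are classified in terms of supersingular ones, by [AHHV] for algebraically closed $C$ and by Henniart–Vignéras [HV] for every $C$. The classification does not show that supersingular representations exist. Whether they do is Question 3 of [Q].

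**Previous results.** Supersingular representations were introduced by Barthel–Livné [BL] and classified for $\mathrm{GL}_2(\mathbb Q_p)$ by Breuil [Br]. Paškūnas [Pa] constructed them for $\mathrm{GL}_2(F)$ for every $F$. Sheth [Sh] found infinite families for $\mathrm{GL}_2(F)$ when $p>3$ and the residue field is not $\mathbb F_p$.

The best general result is due to Herzig–Kozioł–Vignéras [HKV, Theorem A]: supersingular representations exist for all $G$ and $C$ **when $F$ has characteristic $0$**. They expect the same in characteristic $p$, where they note that it seems to be known only for $\mathrm{GL}_2$, outside trivial cases. Their proof uses cocompact lattices and the admissibility of quotients of admissible representations. Neither is available in general in characteristic $p$. The later constructions in [GLS], [LS] and [Ko] allow higher rank in characteristic $p$, but they produce non-admissible representations.

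**Theorem A.** *Suppose that $F$ has characteristic $p$. For every connected reductive $F$-group $G$, every field $C$ of characteristic $p$, and every smooth character $\omega:Z\to C^\times$, there is an irreducible admissible supersingular $C$-representation of $G(F)$ on which $Z$ acts by $\omega$.*

There is no restriction on $p$ or on the ramification of $G$. Together with [HKV], this answers Question 3 of [Q] affirmatively in all cases.

**Method.** We start from the key idea of [HV]: an irreducible admissible representation has a finite-dimensional commutant, so one can extend and descend its coefficient field, and the classification holds over every field. This reduces Theorem A to a finite coefficient field. Over a finite field, a representation parabolically induced from an admissible one is generated by vectors that are *periodic* under a Hecke operator $U_v$.

We write $F=k_v$ for a global function field $k$ and consider mod $p$ automorphic forms killed by certain Hecke operators at almost all places. They form a non-zero admissible representation $\Pi$ of $G(F)$, although the automorphic quotient need not be compact. The main new ingredient is Theorem B in §4, proved by a Chevalley–Warning argument: a form killed by $U_w$ for almost all $w$ cannot be periodic under any $U_v$, unless it is zero. From this we deduce that every irreducible subrepresentation of $\Pi$ is supersingular.

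The idea of using Hecke eigenvalues away from $v$ to force supersingularity appears in [HKV] for $\mathrm{PGL}_n(D)$, where it is carried out with Galois representations. Theorem B is analogous to the Grothendieck–Katz semicontinuity of Newton polygons, which we do not use.

## 2. Results used from Henniart–Vignéras

We use the numbering of the December 2017 version of [HV]. Parabolic subgroups are standard with respect to a fixed minimal one.

**(HV1) Classification** (Theorems 4 and 9). Supersingular is equivalent to supercuspidal. Every irreducible admissible $C$-representation is a quotient of some $\operatorname{Ind}_{Q(F)}^{G(F)}e_Q(\sigma)$. Here $P\subset Q$ are parabolic subgroups, $\sigma$ is an irreducible admissible supersingular representation of the Levi quotient of $P(F)$, and $e_Q(\sigma)$ is an extension to $Q(F)$ of the inflation of $\sigma$ to $P(F)$.

**(HV2) Change of field** (Theorems 1 and 10, Corollary 4, Lemma 6). Let $\pi$ be irreducible and admissible over $C$, and let $C'/C$ be a field extension. Then $\pi_{C'}$ has finite length. Its irreducible subquotients are admissible, and each is supersingular if and only if $\pi$ is. For $C'=\overline C$ they descend to a finite extension of $C$. Conversely, every irreducible admissible $\overline C$-representation that descends to a finite extension of $C$ embeds in $\pi_{\overline C}$ for some such $\pi$.

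## 3. Unipotent groups over function fields

In §§3–5, $k$ is a global field of characteristic $p$ with adele ring $\mathbb A$, and $G$ is a connected reductive $k$-group. For each place $w$ we fix a uniformizer $\varpi_w\in\mathcal O_w$, which we also view as an idele. An idele is *integral* if it lies in $\prod_w\mathcal O_w$.

For a $k$-cocharacter $\nu$ of $G$, let $M_\nu$ be its centralizer. Let $R_\nu$ and $N_\nu=R_{-\nu}$ be the unipotent radicals of the two associated opposite parabolic subgroups, where $\nu$ has positive weights on $R_\nu$. Put $R=R_\nu$ and write
$$x\cdot r=\nu(x)r\nu(x)^{-1}.$$

**Coordinates.** Let $A$ be a split torus containing the image of $\nu$. The ring $k[R]$ is positively graded by $\nu$. Lift a basis of $A$-eigenvectors of the cotangent space at $1$ to $A$-eigenfunctions. These generate $k[R]$ by the graded Nakayama lemma, and they are algebraically independent because $R$ is smooth. They identify $R$ with affine $d$-space, with $A$ acting on each coordinate by a root. After reordering,
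$$x\cdot r=(x^{e_1}r_1,\dots,x^{e_d}r_d),\qquad 0<e_1\le\dots\le e_d .$$
The group law has the form
$$(rr')_i=r_i+r'_i+c_i(r,r'),\tag{1}$$
where every monomial of $c_i$ involves both $r$ and $r'$. By homogeneity, $c_i$ involves only coordinates of index less than $i$.

**Polynomial maps.** A map $\varphi:V\to V'$ of $\mathbb F_p$-vector spaces has *degree $\le n$* if $\ell\circ\varphi\circ\iota$ is given by a polynomial of degree $\le n$ for every affine map $\iota:\mathbb F_p^m\to V$ and every linear form $\ell$ on $V'$. It is *polynomial* if this holds for some $n$. No continuity is required.

Degree bounds multiply under composition. A map $\mathbb A^m\to\mathbb A^{m'}$ given by polynomials of degree $\le n$ with adelic coefficients has degree $\le n$. We use the basic identity behind the Chevalley–Warning theorem. If $\varphi:V\to\mathbb F_p$ has degree $\le n$ and $E\subset V$ is a finite affine subspace of dimension greater than $n$, then
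$$\sum_{a\in E}\varphi(a)=0,\tag{2}$$
because every monomial omits a variable.

We also use the following consequence of Riemann–Roch.

**(RR)** If $\mathfrak b\subset\mathbb A$ is a compact open $\prod_w\mathcal O_w$-submodule, then $k+y\mathfrak b=\mathbb A$ for all ideles $y$ of sufficiently large norm.

**Lemma 3.1.**

(a) *Let $D_1,\dots,D_d\subset\mathbb A$ be additive subgroups with $k+D_i=\mathbb A$. There is a polynomial map $\mathrm{red}:R(\mathbb A)\to\prod_iD_i$ with $\mathrm{red}(r)\in R(k)r$.*

(b) *The quotient $R(k)\backslash R(\mathbb A)$ is compact. Every locally constant function $\psi:R(k)\backslash R(\mathbb A)\to\mathbb F_p$ is polynomial on $R(\mathbb A)=\mathbb A^d$.*

*Proof.* (a) Choose an $\mathbb F_p$-linear map $s_i:\mathbb A\to k$ with $x-s_i(x)\in D_i$. Let $\mathrm{red}_i(r)$ be $r$ multiplied on the left by the point of $R(k)$ whose $i$-th coordinate is $-s_i(r_i)$ and whose other coordinates vanish. This map is polynomial. By (1), it preserves the coordinates of index less than $i$ and moves the $i$-th coordinate into $D_i$. Take $\mathrm{red}=\mathrm{red}_d\circ\dots\circ\mathrm{red}_1$.

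(b) By (RR) we may take the $D_i$ compact and open, which gives compactness. The restriction of $\psi$ to $\prod D_i$ factors through a finite quotient of this additive group, so it is polynomial. Hence so is $\psi=\psi\circ\mathrm{red}$. ∎

**Lemma 3.2.** *For every parabolic $k$-subgroup $P$, the set $G(k)P(\mathbb A)$ is dense in $G(\mathbb A)$.*

*Proof.* Let $g\in G(\mathbb A)$, and let $J=\prod J_w$ be a compact open subgroup. By the Iwasawa decomposition, $g_wJ_wP(k_w)=G(k_w)$ for almost all $w$. Let $N^-$ be the unipotent radical of an opposite parabolic subgroup. At each remaining place, the open set $g_wJ_wP(k_w)$ meets the dense big cell $N^-(k_w)P(k_w)$, so it meets $N^-(k_w)$.

Weak approximation on the affine space $N^-$ gives $\gamma\in N^-(k)$ lying in $g_wJ_wP(k_w)$ for all $w$. Since $g_w^{-1}\gamma\in J_w$ for almost all $w$, we have $\gamma\in gJP(\mathbb A)$. Thus $gJ$ meets $G(k)P(\mathbb A)$. ∎

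## 4. A relation between Hecke operators at different places

Keep $\nu$ and $R=R_\nu$, and put $M=M_\nu$. Call a compact open subgroup $R^0=\prod R^0_w$ of $R(\mathbb A)$ *stable* if $x\cdot R^0\subset R^0$ for every integral idele $x$. Every compact open subgroup $J_w\subset R(k_w)$ contains one satisfying the local condition, namely
$$\{r: x\cdot r\in J_w\text{ for all }x\in\mathcal O_w\setminus\{0\}\}.$$
The coordinates of §3 show that this subgroup is open.

Fix a stable $R^0$. The group $G(\mathbb A)$ acts on functions by right translation, and a function is *smooth* if its stabilizer is open. For $f$ smooth and fixed by $R^0$, and $x$ an integral idele, put
$$U_xf=\sum_{r\in R^0/x\cdot R^0}r\nu(x)f .$$
This is the Hecke action used in the theory of ordinary parts [Em]. It satisfies $U_{xy}=U_xU_y$. Write $U_w=U_{\varpi_w}$.

**Theorem B.** *Let $f:G(k)\backslash G(\mathbb A)\to C$ be smooth and fixed by $R^0$. Suppose that $U_wf=0$ for almost all $w$, and let $v$ be any place. Then for each $g\in R(\mathbb A)M(\mathbb A)$ we have $(U_v^nf)(g)=0$ for all large $n$. In particular, if $U_v^jf=f$ for some $j\ge1$, then $f=0$.*

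*Proof.* The last assertion follows from the first, from left invariance under $G(k)$, and from Lemma 3.2.

*Step 1: a sum with one surviving term.* Let $S$ be a finite set of places containing $v$, at least one other place, and every $w$ with $U_wf\ne0$. Let $E_n$ be the set of $a\in k$ such that

- $\operatorname{ord}_v(a)\ge -n$, and $a$ is integral at every other place;
- $a\equiv1\pmod{\varpi_w}$ for all $w\in S\setminus\{v\}$.

This is a finite affine $\mathbb F_p$-space containing $1$ but not $0$. By Riemann–Roch, its dimension tends to infinity with $n$. For $a\in E_n$ the idele $a\varpi_v^n$ is integral.

An element $a\ne1$ of $E_n$ is not constant. It therefore has a pole at $v$ and a zero at some place $w$, and necessarily $w\notin S$. Then $a\varpi_v^n=x'\varpi_w$ with $x'$ integral, so $U_{a\varpi_v^n}f=U_{x'}U_wf=0$. Hence
$$U_v^nf=\sum_{a\in E_n}U_{a\varpi_v^n}f.\tag{3}$$

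*Step 2: unfolding.* Write $g=r_0m$ with $r_0\in R(\mathbb A)$ and $m\in M(\mathbb A)$. Put
$$L=mR^0m^{-1},\qquad L_n=\varpi_v^n\cdot L,\qquad \phi(\xi)=f\bigl(\xi\, m\,\nu(\varpi_v^n)\bigr).$$
Then $\phi$ is a function on the finite set $R(k)\backslash R(\mathbb A)/L_n$. Since $m$ centralizes $\nu$, we have $a\cdot L_n\subset L$ for $a\in E_n$. Left invariance of $f$ under $\nu(a)\in G(k)$ gives
$$(U_{a\varpi_v^n}f)(g)=\sum_{\eta\in r_0L/a\cdot L_n}\phi(a^{-1}\cdot\eta)=\sum_\xi c(a,\xi)\phi(\xi).\tag{4}$$
Here $\xi$ runs over representatives of $R(k)\backslash R(\mathbb A)/L_n$. The integer $c(a,\xi)$ counts the cosets of $a\cdot L_n$ that are contained in $r_0L$ and lie in the $R(k)$-orbit of $(a\cdot\xi)(a\cdot L_n)$.

Such cosets exist exactly when $a\cdot\xi\in R(k)r_0L$. Suppose they do. Any element of $R(k)$ carrying one of them to another stabilizes $r_0L$. So they form a single orbit under the finite group $\Gamma=R(k)\cap r_0Lr_0^{-1}$, and their stabilizers in $R(k)$ lie in $\Gamma$. The automorphism $r\mapsto a\cdot r$ preserves $R(k)$, so these stabilizers have the same order as the stabilizer of $\xi L_n$. Thus
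$$c(a,\xi)=\frac{|\Gamma|}{|R(k)\cap\xi L_n\xi^{-1}|},$$
which does not depend on $a$.

Let $\psi$ be the characteristic function of $R(k)r_0L$. We have shown that $c(a,\xi)=c(\xi)\psi(a\cdot\xi)$ for integers $c(\xi)$ independent of $a\in E_n$. By (3) and (4),
$$(U_v^nf)(g)=\sum_\xi c(\xi)\phi(\xi)\sum_{a\in E_n}\psi(a\cdot\xi).$$

*Step 3: vanishing modulo $p$.* By Lemma 3.1(b), the function $\psi$, viewed with values in $\mathbb F_p$, has some finite degree $d_\psi$. The function $\psi$ does not depend on $n$. The map
$$a\longmapsto\psi(a^{e_1}\xi_1,\dots,a^{e_d}\xi_d)$$
therefore has degree at most $e_dd_\psi$ for every $\xi$ and every $n$. Once $\dim E_n>e_dd_\psi$, every inner sum vanishes by (2). ∎

## 5. A spherical Hecke operator

Fix a place $w$ at which $G$ has a reductive model over $\mathcal O=\mathcal O_w$, and let $q$ be the order of the residue field. Let $\mu$ be a cocharacter of this model. In this section only, we identify groups with their $k_w$-points and put
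$$K=G(\mathcal O),\quad t=\mu(\varpi_w),\quad M=M_\mu,\quad R=R_\mu,\quad N=N_\mu.$$
A finitely supported function $h$ on $K\backslash G/K$ acts on $K$-fixed vectors by $hu=\sum_{y\in G/K}h(y)\,yu$. On $R(\mathcal O)$-fixed vectors put
$$Uu=\sum_{r\in R(\mathcal O)/tR(\mathcal O)t^{-1}}rtu.$$

**Lemma 5.1.** *There is a finitely supported function $h:K\backslash G/K\to\mathbb F_p$ with the following properties.*

(a) *$\sum_{y\in G/K}h(y)\phi(y)=\phi(t)$ for every function $\phi:N\backslash G/K\to C$.*

(b) *$U(hu)=U^2u$ for every $K$-fixed vector $u$ in a $C$-representation of $G$.*

*Proof.* Choose a Borel pair of $M$ over $\mathcal O$. Multiplying its Borel subgroup by $R$ gives a Borel subgroup $B'$ of $G$, with unipotent radical $N'$. Let $I\subset K$ be the corresponding Iwahori subgroup. Let $\Lambda$ be the cocharacter lattice of the maximal split subtorus of the chosen torus, and let $W$ be the relative Weyl group. Then $\mu\in\Lambda$ is dominant. Put $2\rho=\sum\beta$ and $\ell(\lambda)=\sum|\langle\beta,\lambda\rangle|$, summing over the relative roots in $N'$ with multiplicity.

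Let $T_\lambda$ be the characteristic function of $I\lambda(\varpi_w)I$ in the real Iwahori–Hecke algebra, with $\operatorname{vol}(I)=1$. We use two standard facts.

- *Bernstein elements* ([Vi], recalled in [HKV, §2.3]; inversion on $G$ converts their convention to ours). The assignment $\theta_\lambda=q^{-\langle\rho,\lambda\rangle}T_\lambda$ for dominant $\lambda$ extends to a homomorphism from $\Lambda$ to the units of the algebra. Each $\Theta_\lambda=q^{\ell(\lambda)/2}\theta_\lambda$ is integer-valued, and $z=\sum_{\lambda\in W\mu}\Theta_\lambda$ is central.
- *The mod $p$ Satake transform* ([He], [HV-S]). For an unramified group, the map $\mathbb F_p[G/K]^K\to\mathbb F_p[N'\backslash G/K]$ is injective, and the spherical Hecke algebra is commutative.

Let $e=[K]\in\mathbb Z[G/K]$. Since $z$ commutes with the characteristic function of $K$, the vector $ze$ is fixed by $K$. Define $h$ to be its reduction modulo $p$. Then $hu=zu$ for every $K$-fixed vector $u$ in a $C$-representation.

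(b) By the Iwahori decomposition, $T_\mu=\Theta_\mu$ acts on $I$-fixed vectors as $U$. We have $\Theta_\mu\Theta_\lambda=q^m\Theta_{\mu+\lambda}$, where
$$m=\tfrac12\bigl(\ell(\mu)+\ell(\lambda)-\ell(\mu+\lambda)\bigr)$$
is a non-negative integer. It vanishes only if $\lambda$ and $\mu$ lie in a common closed Weyl chamber. For $\lambda\in W\mu$ this means $\lambda=\mu$. Hence $T_\mu z\equiv T_\mu^2\pmod p$, which proves (b).

(a) Let $j:\mathbb R[G/K]\to\mathbb R[N'\backslash G/K]=\mathbb R[\Lambda]$ be the natural map. For dominant $\lambda$, the set $I\lambda(\varpi_w)I/I$ has $q^{\langle2\rho,\lambda\rangle}$ elements, all represented in $N'\lambda(\varpi_w)$. So for $I$-fixed $u$,
$$j(\theta_\lambda u)=q^{\langle\rho,\lambda\rangle}[\lambda]\,j(u),$$
first for dominant $\lambda$ and then for all $\lambda$. Thus $j(ze)=\sum_{\lambda\in W\mu}q^{\langle\rho,\mu+\lambda\rangle}[\lambda]$.

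The longest element of $W$ has a representative in $K$. So if $N''$ is opposite to $N'$, the image of $ze$ in $\mathbb Z[N''\backslash G/K]$ is
$$\sum_{\lambda\in W\mu}q^{\langle\rho,\mu-\lambda\rangle}[\lambda]\equiv[\mu]\pmod p.$$
Let $h_M$ be the image of $h$ in $\mathbb F_p[N\backslash G/K]=\mathbb F_p[M/M(\mathcal O)]$. Both $h_M$ and $[tM(\mathcal O)]$ are fixed by $M(\mathcal O)$, and they have the same image in $\mathbb F_p[(N''\cap M)\backslash M/M(\mathcal O)]$. By injectivity of the Satake transform for $M$ they are equal. This is (a). ∎

## 6. An admissible space of automorphic forms

From now on $F$ has characteristic $p$ and $G$ is as in Theorem A. We begin with a standard approximation argument.

**Lemma 6.1.** *There are a global field $k$, a place $v$ with $k_v=F$, and a connected reductive $k$-group whose base change to $F$ is $G$ and whose $k$-rank equals the $F$-rank of $G$.*

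*Proof.* Write $F=\mathbb F_q((T))$ and put $k_0=\mathbb F_q(T)$. The group $G$ and a maximal split torus spread out to a reductive group scheme $\mathcal G$ and a split subtorus over the spectrum $Y$ of a finitely generated $k_0$-subalgebra of $F$. Since $F/k_0$ is separable, we may shrink $Y$ so that it is étale over an affine space over $k_0$.

Let $y\in Y(F)$ be the tautological point. The scheme of isomorphisms between $\mathcal G_{Y_F}$ and $G\times Y_F$ is smooth over $Y_F$ [SGA3, XXIV, §1], and it has an $F$-point above $y$. Smooth morphisms are open on $F$-points. Hence $\mathcal G_{y'}\simeq G$ for all $y'\in Y(F)$ near $y$, and some such $y'$ maps to a $k_0$-point of the affine space. This $y'$ is defined over a finite extension $k\subset F$ of $k_0$. The field $k$ is dense in $F$, and the fibre of $\mathcal G$ over this $k$-point is the required group. ∎

We denote the $k$-group again by $G$. Choose a maximal $k$-split torus $A$ and a minimal $k$-parabolic subgroup $B\supset A$, with unipotent radical $N_B$ and simple roots $\Delta$. By equality of ranks, these are also such data over $F$.

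For $\alpha\in\Delta$ choose a cocharacter $\mu_\alpha$ of $A$ with
$$\langle\alpha,\mu_\alpha\rangle<0,\qquad\langle\beta,\mu_\alpha\rangle=0\quad(\beta\in\Delta\setminus\{\alpha\}).$$
Write $M_\alpha,N_\alpha,R_\alpha$ for the groups attached to $\mu_\alpha$ in §3. The groups $P_\alpha=M_\alpha N_\alpha$ are the maximal proper standard parabolic subgroups. Put
$$t_{w,\alpha}=\mu_\alpha(\varpi_w),\qquad A^+=\{a\in A(\mathbb A):|\beta(a)|\ge1\text{ for all }\beta\in\Delta\}.$$
Let $T^+\subset A^+$ be the monoid generated by the $t_{v,\alpha}$. For $b\in B(\mathbb A)$, let $\delta(b)$ be the factor by which $n\mapsto bnb^{-1}$ multiplies volumes in $N_B(\mathbb A)$. Then $\delta(t_{w,\alpha})\ge2$.

**Reduction theory** ([Ha], [Sp]) gives two facts. First, if $B(\mathbb A)^1$ is the common kernel of the norms of the $k$-characters of $B$, then $B(\mathbb A)^1=B(k)\Omega_1$ with $\Omega_1$ compact. Second, $G(\mathbb A)=G(k)B(c)\Omega_2$ for some compact $\Omega_2$ and some $c>0$. Here $B(c)\subset B(\mathbb A)$ is the set on which the natural extensions of the $|\alpha|$, for $\alpha\in\Delta$, are all at least $c$.

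The group generated by $Z$ and $T^+$ has image of finite index in $B(\mathbb A)/B(\mathbb A)^1$. So $B(c)$ lies in finitely many right translates of $B(\mathbb A)^1ZT^+$. Moreover $\bigcup_{t\in T^+}t^{-1}\Omega_1t$ is relatively compact. Therefore
$$G(\mathbb A)=G(k)\,Z\,T^+\,\Omega\qquad\text{for some compact }\Omega.\tag{5}$$

**The representation $\Pi$.** Choose a finite set $S$ of places, containing $v$ and at least one other place, such that $G$ and $A$ extend to a reductive group and a split subtorus over the $S$-integers. Put $K_w=G(\mathcal O_w)$ for $w\notin S$. For $w\in S\setminus\{v\}$ choose a compact open pro-$p$ subgroup $K_w$. Let $K^v=\prod_{w\ne v}K_w$.

Fix a **finite** field $\mathbb F$ of characteristic $p$ and a smooth character $\omega:Z\to\mathbb F^\times$. Let $\mathcal A$ be the space of smooth functions $f:G(\mathbb A)/K^v\to\mathbb F$ satisfying
$$f(\gamma zg)=\omega(z)f(g)\qquad(\gamma\in G(k),\ z\in Z\subset G(k_v)).$$
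For $w\notin S$ and $\alpha\in\Delta$, let $h_{w,\alpha}$ be the operator attached to $\mu_\alpha$ by Lemma 5.1. These operators act on $\mathcal A$, and they commute with each other and with $G(F)$. Define
$$\Pi=\{f\in\mathcal A: h_{w,\alpha}f=0\text{ for all }w\notin S,\ \alpha\in\Delta\}.$$

Let $K_v\subset G(F)$ be any compact open pro-$p$ subgroup. Put
$$K=K_vK^v,\qquad X_K=G(k)Z\backslash G(\mathbb A)/K,\qquad\Gamma_g=G(k)\cap gKg^{-1}.$$
The group $\Gamma_g$ is discrete and compact, and it embeds in a conjugate of $K_v$. So it is a finite $p$-group. Its order depends only on the class of $g$ in $X_K$.

**Lemma 6.2.**

(a) *For every $g$ there is $f_g\in\mathcal A^{K_v}$ supported on the class of $g$ in $X_K$, with $f_g(g)=1$.*

(b) *For every $x\in G(\mathbb A)$ there is $c_x>0$ such that $|\Gamma_{bx}|\ge c_x\delta(b)$ for all $b\in B(\mathbb A)$.*

(c) *The space $V_m$ of $f\in\mathcal A^{K_v}$ that vanish wherever $|\Gamma_g|>m$ is finite-dimensional and stable under all $h_{w,\alpha}$.*

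*Proof.* (a) We must show that $\omega(z)=1$ whenever $z=\gamma g\kappa g^{-1}$ with $z\in Z$, $\gamma\in G(k)$ and $\kappa\in K$. The product formula gives $|\chi(z)|=1$ for all $k$-characters $\chi$ of $G$. By equality of ranks, these have finite index among the $F$-characters. So $z$ lies in a compact subgroup of $Z$.

It follows that $\gamma$ lies in a compact subgroup of $G(\mathbb A)$ and has finite order. Looking at a place of $S\setminus\{v\}$ shows that this order is a power $p^j$. Then $z^{p^j}$ lies in the pro-$p$ group $Z\cap K_v$, on which $\omega$ is trivial. Hence $\omega(z)=1$.

(b) Normalize Haar measure so that $N_B(k)\backslash N_B(\mathbb A)$ has volume $1$. Every compact open subgroup $J'\subset N_B(\mathbb A)$ then satisfies $|N_B(k)\cap J'|\ge\operatorname{vol}(J')$. Apply this to $J'=b\,(N_B(\mathbb A)\cap xKx^{-1})\,b^{-1}$.

(c) By (5) and (b), only finitely many classes in $X_K$ have $|\Gamma_g|\le m$. So $V_m$ is finite-dimensional.

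View $h=h_{w,\alpha}$ as a function on $K\backslash G(\mathbb A)/K$, so that
$$(hf)(g)=\sum_{y\in G(\mathbb A)/K}h(y)f(gy).$$
The $p$-group $g^{-1}\Gamma_gg\subset K$ permutes the cosets $yK$ and preserves the summands. In characteristic $p$ only the fixed cosets contribute, and these satisfy $\Gamma_g\subset\Gamma_{gy}$. If $|\Gamma_g|>m$ and $f\in V_m$, all such terms vanish. ∎

The next lemma says that, far out in a cusp, $h_{w,\alpha}$ acts as a translation. The first half of its proof is the usual argument for the compact support of cusp forms over function fields.

**Lemma 6.3.** *Let $w\notin S$, $\alpha\in\Delta$, and $x\in G(\mathbb A)$ with $x_w\in B(k_w)$. There is a constant $c$ such that*
$$(h_{w,\alpha}f)(ax)=f(ax\,t_{w,\alpha})$$
*for all $f\in\mathcal A^{K_v}$ and all $a\in A^+$ with $|\alpha(a)|\ge c$.*

*Proof.* Put $N=N_\alpha$. Choose a finite set $Y\subset G(k_w)$ containing $t_{w,\alpha}$ such that $YK_w$ contains the support of $h_{w,\alpha}$. In the coordinates of §3, the open subgroup
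$$J=N(\mathbb A)\cap\bigcap_{y\in Y}xyK(xy)^{-1}$$
contains $\mathfrak b^d$ for some $\mathfrak b$ as in (RR). So $aJa^{-1}\supset\prod_i\beta_i(a)\mathfrak b$, where the $\beta_i$ are the roots in $N$.

For $a\in A^+$ we have $|\beta_i(a)|\ge|\alpha(a)|$. When $|\alpha(a)|$ is large, (RR) and Lemma 3.1(a) therefore give $N(\mathbb A)=N(k)\,aJa^{-1}$. Hence $f(naxy)=f(axy)$ for all $n\in N(\mathbb A)$ and $y\in Y$.

Since $ax$ normalizes $N(k_w)$, the function $y\mapsto f(axy)$ is left $N(k_w)$-invariant on $N(k_w)YK_w$. Extend it by zero to $G(k_w)$ and apply Lemma 5.1(a). ∎

**Proposition 6.4.** *The representation $\Pi$ of $G(F)$ is admissible and non-zero. Every element of $\Pi^{K_v}$ has finite support in $X_K$.*

*Proof. Admissibility.* Fix $w\notin S$. By (5) and the Iwasawa decomposition at $w$,
$$G(\mathbb A)=G(k)ZT^+XK$$
for a finite set $X$ whose elements satisfy $x_w\in B(k_w)$. Apply Lemma 6.3 to the finitely many elements $xt_{w,\alpha}^{-1}$. We obtain a constant $c$ with the following property: if $f\in\mathcal A^{K_v}$ is killed by $h_{w,\alpha}$, then $f(ax)=0$ for all $x\in X$ and all $a\in T^+$ with $|\alpha(a)|\ge c$.

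Only finitely many $a\in T^+$ satisfy $|\alpha(a)|<c$ for every $\alpha$. So the common kernel on $\mathcal A^{K_v}$ of the operators $h_{w,\alpha}$, $\alpha\in\Delta$, is supported on a fixed finite subset of $X_K$. This kernel is finite-dimensional and contains $\Pi^{K_v}$.

*Non-vanishing.* Suppose $\Pi^{K_v}=0$. By the finite-dimensionality just proved, finitely many of the operators $h_{w,\alpha}$ already have zero common kernel on $\mathcal A^{K_v}$. Call them $h_1,\dots,h_r$, and let $t_1,\dots,t_r\in A^+$ be the corresponding elements $t_{w,\alpha}$.

By Lemma 6.3 with $x=1$, there is $s\in T^+$ such that $(h_if)(sa)=f(sat_i)$ for all $i$, all $a\in A^+$ and all $f\in\mathcal A^{K_v}$. In multi-index notation, it follows that
$$(h^{\mathbf n}f_s)(s)=f_s(st^{\mathbf n}).\tag{6}$$
Since $\delta(t^{\mathbf n})\ge2^{|\mathbf n|}$, Lemma 6.2(b) gives $|\Gamma_{st^{\mathbf n}}|>|\Gamma_s|$ for large $|\mathbf n|$. So (6) vanishes for $|\mathbf n|\ge n_0$, say.

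Now $f_s$ lies in the finite-dimensional space $V=V_{|\Gamma_s|}$. Let $\mathbb T\subset\operatorname{End}(V)$ be the commutative unital algebra generated by the $h_i$. Every maximal ideal of this Artinian ring kills a non-zero vector of its faithful module $V$. As the $h_i$ have zero common kernel, they generate the unit ideal. Taking the $n_0$-th power of this ideal, we can write $1\in\mathbb T$ as a linear combination of monomials $h^{\mathbf n}$ with $|\mathbf n|\ge n_0$. Applying this to $f_s$ and evaluating at $s$ gives $1=0$, a contradiction. ∎

## 7. Proof of Theorem A

**Lemma 7.1.** *Let $\alpha\in\Delta$, and let $\tau$ be an admissible $\mathbb F$-representation of $M_\alpha(F)$. Every $G(F)$-map $\operatorname{Ind}_{P_\alpha(F)}^{G(F)}\tau\to\Pi$ is zero.*

*Proof.* We use §4 with $\nu=2\mu_\alpha$ and $R=R_\alpha$. Choose a stable $R^0$ with $R^0_w=R(\mathcal O_w)$ for $w\notin S$ and $R^0_w\subset K_w$ for $w\in S\setminus\{v\}$. For $w\notin S$, the operator $U_w$ is the square of the operator $U$ of §5. By Lemma 5.1(b), every $f\in\Pi^{R^0_v}$ satisfies
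$$U_wf=U(h_{w,\alpha}f)=0\qquad(w\notin S).$$
Theorem B shows that $U_v$ has no non-zero periodic vector in $\Pi^{R^0_v}$.

Put $t=\nu(\varpi_v)$, which is central in $M_\alpha(F)$. For $u\in\tau$, let $\varphi_u$ be the element of the induced representation that is supported on $P_\alpha(F)R^0_v$ and equal to $u$ on $R^0_v$. It is fixed by $R^0_v$. The function $t\varphi_u$ is supported on $P_\alpha(F)\,tR^0_vt^{-1}$ and equals $\tau(t)u$ on $tR^0_vt^{-1}$. Summing its translates gives
$$U_v\varphi_u=\varphi_{\tau(t)u}.$$

The vectors of $\tau$ fixed by a given open subgroup form a finite set, because $\tau$ is admissible and $\mathbb F$ is finite. The element $t$ permutes this set. So every $\varphi_u$ is periodic under $U_v$, and its image in $\Pi$ is zero.

Finally, the $\varphi_u$ generate the induced representation. Their translates by $R(F)t^{\mathbb Z}$ span all sections with compact support in the open cell of $P_\alpha(F)\backslash G(F)$, and finitely many translates of that cell cover this compact totally disconnected space. ∎

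**Lemma 7.2.** *Let $\alpha\in\Delta$. The group $N_\alpha(F)$ does not act trivially on any non-zero subrepresentation $\pi\subset\Pi$.*

*Proof.* Suppose it does. The kernel $H$ of $\pi$ is normal in $G(F)$. So it contains the root groups of $\pm\alpha$, and hence a representative of the reflection $s_\alpha$. Taking a commutator with $t_{v,\alpha}$ shows that $H$ contains $(\mu_\alpha-s_\alpha\mu_\alpha)(\varpi_v)$. This cocharacter is a non-zero multiple of $\alpha^\vee$. Its antidominant Weyl conjugate gives an element $t\in H\cap A(F)$ with $\delta(t)>1$.

Take $0\ne f\in\pi$, fixed by some $K_v$. By Lemma 3.2, $f(b)\neq0$ for some $b\in B(\mathbb A)$. Then $f(bt^n)=f(b)\ne0$ for all $n$. But $|\Gamma_{bt^n}|\to\infty$ by Lemma 6.2(b), so $f$ has infinite support in $X_K$. This contradicts Proposition 6.4. ∎

**Finite coefficient fields.** Every non-zero subrepresentation of $\Pi$ has non-zero invariants under the pro-$p$ group $K_v$. Choose one whose space of invariants has the least dimension. The subrepresentation $\pi$ generated by these invariants is irreducible. It is admissible, and $Z$ acts on it by $\omega$.

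Apply (HV1) over $\mathbb F$ to write $\pi$ as a quotient of $\operatorname{Ind}_{Q(F)}^{G(F)}e_Q(\sigma)$, with $P\subset Q$. The representation $e_Q(\sigma)$ is admissible because it extends $\sigma$.

If $Q\ne G$, then $Q\subset P_\alpha$ for some $\alpha$. Parabolic induction is transitive and preserves admissibility, so this contradicts Lemma 7.1. Hence $Q=G$. Then $\pi$ is a quotient of $e_G(\sigma)$, so the unipotent radical of $P(F)$ acts trivially on $\pi$. If $P\ne G$, this radical contains some $N_\alpha(F)$, contradicting Lemma 7.2. So $P=G$, and $\pi\simeq\sigma$ is supersingular. This proves Theorem A for finite $C$.

**Arbitrary coefficient fields.** Let $\omega:Z\to C^\times$ be smooth. Let $G(F)^1$ be the common kernel of the absolute values of the $F$-characters of $G$. Then $G(F)/G(F)^1$ is a lattice, $Z^1=Z\cap G(F)^1$ is compact, and $Z\simeq Z^1\times\mathbb Z^r$ for some $r$.

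The finite group $\omega(Z^1)$ generates a finite subfield $\mathbb F\subset C$. Let $\omega_0:Z\to\mathbb F^\times$ agree with $\omega$ on $Z^1$ and be trivial on $\mathbb Z^r$. Extend $\omega\omega_0^{-1}$ to a character
$$\chi:G(F)/G(F)^1\to\overline C^\times.$$
Its values lie in a finite extension of $C$.

By the finite case, there is an irreducible admissible supersingular $\mathbb F$-representation with central character $\omega_0$. Apply (HV2) to $C/\mathbb F$ and then to $\overline C/C$. This gives an irreducible admissible supersingular $\overline C$-representation $\pi'$ with central character $\omega_0$ that descends to a finite extension of $C$.

Twisting preserves supercuspidality. So $\pi'\otimes\chi$ is supersingular, has central character $\omega$, and descends to a finite extension of $C$. By (HV2) it embeds in $\pi_{\overline C}$ for some irreducible admissible supersingular $C$-representation $\pi$. As a $C$-representation, $\pi_{\overline C}$ is a direct sum of copies of $\pi$. Hence $\pi'\otimes\chi$ contains a copy of $\pi$, and $Z$ acts on $\pi$ by $\omega$. This proves Theorem A. ∎

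## References

- **[AHHV]** N. Abe, G. Henniart, F. Herzig, M.-F. Vignéras, *A classification of irreducible admissible mod p representations of p-adic reductive groups*, J. Amer. Math. Soc. 30 (2017).
- **[BL]** L. Barthel, R. Livné, *Irreducible modular representations of GL₂ of a local field*, Duke Math. J. 75 (1994).
- **[Br]** C. Breuil, *Sur quelques représentations modulaires et p-adiques de GL₂(ℚₚ) I*, Compositio Math. 138 (2003).
- **[Em]** M. Emerton, *Ordinary parts of admissible representations of p-adic reductive groups I*, Astérisque 331 (2010).
- **[GLS]** E. Ghate, D. Le, M. Sheth, *Non-admissible irreducible representations of p-adic GLₙ in characteristic p*, Represent. Theory 27 (2023); erratum (2024).
- **[Ha]** G. Harder, *Minkowskische Reduktionstheorie über Funktionenkörpern*, Invent. Math. 7 (1969).
- **[He]** F. Herzig, *A Satake isomorphism in characteristic p*, Compos. Math. 147 (2011).
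- **[HKV]** F. Herzig, K. Kozioł, M.-F. Vignéras, *On the existence of admissible supersingular representations of p-adic reductive groups*, with an appendix by S. W. Shin, Forum Math. Sigma 8 (2020); arXiv:1905.00053.
- **[HV]** G. Henniart, M.-F. Vignéras, *Representations of a p-adic group in characteristic p*, arXiv preprint, December 2017; Proc. Sympos. Pure Math. 101 (2019).
- **[HV-S]** G. Henniart, M.-F. Vignéras, *A Satake isomorphism for representations modulo p of reductive groups over local fields*, J. reine angew. Math. 701 (2015).
- **[Ko]** K. Kozioł, *Non-equivalence of pro-p-Iwahori invariants*, arXiv:2608.19570.
- **[LS]** D. Le, M. Singh, *On the existence of nonadmissible irreducible smooth representations of p-adic GLₙ*, arXiv:2611.05552.
- **[Pa]** V. Paškūnas, *Coefficient systems and supersingular representations of GL₂(F)*, Mém. Soc. Math. Fr. 99 (2004).
- **[Q]** N. Abe, G. Henniart, F. Herzig, M.-F. Vignéras, *Questions on mod p representations of reductive p-adic groups*, arXiv:1703.02063.
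- **[SGA3]** M. Demazure, A. Grothendieck, *Schémas en groupes III*, Lecture Notes in Math. 153.
- **[Sh]** M. Sheth, *On irreducible supersingular representations of GL₂(F)*, arXiv:2210.07283.
- **[Sp]** T. A. Springer, *Reduction theory over global fields*, Proc. Indian Acad. Sci. Math. Sci. 104 (1994).
- **[Vi]** M.-F. Vignéras, *The pro-p Iwahori Hecke algebra of a reductive p-adic group*, I, Compos. Math. 152 (2016); II, Münster J. Math. 7 (2014).
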